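\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\title{Dual orbits in $G^\mathbb C$-flag manifolds\\ and the homology of smooth representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\db}{\bar\partial}
\newcommand{\m}{\medskip\noindent}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
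\begin{document}
\maketitle

\begin{abstract}
Let $(\gamma,\kappa)$ be a dual pair of orbits in a flag manifold of $G^\C$, and let $\fu$ be the nilradical of the isotropy algebra at a point of $\gamma\cap\kappa$. It is shown that the $\fu$-homology of the smooth globalization of a Harish-Chandra module is Hausdorff and is an explicit completion of the $\fu$-homology of the module itself. This contains Vogan's comparison conjecture for the smooth and distribution globalizations, and hence Casselman's comparison theorem for every real parabolic subgroup. The key ingredient is a closed range criterion for complexes of Fr\'echet representations, which requires only a finite-dimensionality condition at one point of each $G$-orbit in the full flag manifold.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and Notation}

Throughout, $G$ is a connected real form of a connected complex semisimple group $G^\C$ with Lie algebra $\fg$. We fix a maximal compact subgroup $K$ with Cartan involution $\theta$, and a bar denotes conjugation with respect to $G$. A point $z$ of a flag manifold $Z=G^\C/Q$ has a parabolic isotropy algebra $\fq_z$ with nilradical $\fu_z$. For points of the full flag manifold $X$ we write $\fb_x$ and $\fn_x$ instead.

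\m
The $G$-orbits in $Z$ are finite in number (\cite{W}). They are matched with the $K^\C$-orbits in dual pairs $(\gamma,\kappa)$, those for which $\gamma\cap\kappa$ is a single $K$-orbit (\cite{M}, \cite{MUV}, \cite{BL}). The points of these intersections will be called \emph{special}. Equivalently, $z$ is special if $\fq_z$ contains a Cartan subalgebra $\ft$ which is stable under $\theta$ and conjugation.

\m
Huckleberry and Ntatin (\cite{HN}) deform $\gamma\cap\kappa$ to cycles $M_g=g(\kappa)\cap\gamma$ and, for non-Hermitian $G$, identify the parameter space with the Akhiezer--Gindikin domain $\Omega_{AG}$. Behind this geometry lies a question about representations. If $V$ is a Harish-Chandra module, the Lie algebra homology $H_p(\fu_z,V)$ varies homogeneously along $\kappa$. If $V^\infty$ is the associated smooth representation of $G$, then $H_p(\fu_z,V^\infty)$ varies homogeneously along $\gamma$. One would like to know how the two are related where the orbits meet. We answer this for all dual pairs in all flag manifolds.

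\m
An \emph{SF-representation} is a smooth Fr\'echet representation of moderate growth. It is \emph{Casselman--Wallach (CW)} if its $K$-finite vectors form a Harish-Chandra module, i.e., an admissible $(\fg,K)$-module of finite length. By the theorem of Casselman and Wallach (\cite{C}, \cite{Wa}), every Harish-Chandra module $V$ comes from a unique CW-representation $V^\infty$, the functor $V\mapsto V^\infty$ is an exact equivalence, and morphisms of CW-representations have closed range. Homology groups carry the quotient topology; calling one of them CW includes the assertion that it is Hausdorff. The group $H_p(\fu,V^\infty)$ is that of the standard complex $\Lambda\fu\otimes V^\infty$.

\m
Let $z$ be special, and let $\fq_z=\fm+\fu_z$ be the Levi decomposition with $\ft\subset\fm$. Let $\xi\in\ft$ be the grading element, so that $\operatorname{ad}\xi$ has integral eigenvalues, zero on $\fm$ and positive on $\fu_z$. Then $\theta\xi=-\bar\xi$. The centralizer $L$ of $\xi$ in $G$ is a reductive group with complexified Lie algebra $\fl=\fm\cap\bar\fm$, and it centralizes $a:=\xi+\bar\xi$. Our main result is the following.

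\begin{thm}\label{main}
Let $z\in\gamma\cap\kappa$ for a dual pair $(\gamma,\kappa)$, and let $V$ be a Harish-Chandra module. Then $H_p(\fu_z,V)$ is the direct sum of the generalized eigenspaces $W_\mu$ of $a$, and each $W_\mu$ is a Harish-Chandra module for $L$. The space $H_p(\fu_z,V^\infty)$ is Hausdorff, and the map induced by $V\subset V^\infty$ extends to a topological $L$-isomorphism
\[
\prod_\mu W_\mu^\infty\;\cong\;H_p(\fu_z,V^\infty).
\]
\end{thm}

Every $G$-orbit contains a special point. Thus $H_p(\fu,V^\infty)$ is Hausdorff for the nilradical $\fu$ of \emph{any} parabolic subalgebra of $\fg$. If $\fm=\bar\fm$, the product is finite and one obtains the following.

\begin{cor}\label{vogan}
Let $\fq=\fl+\fu$ be a parabolic subalgebra whose Levi factor $\fl$ is stable under $\theta$ and conjugation. Then $H_p(\fu,V^\infty)$ is the CW-representation of $L$ with Harish-Chandra module $H_p(\fu,V)$.
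\end{cor}

This covers real and $\theta$-stable parabolic subalgebras as well as the mixed cases. It was conjectured by Vogan for each of the four canonical globalizations (\cite{V}, Conj.~10.3). The minimal globalization was treated by Hecht and Taylor for Borel subalgebras (\cite{HT2}) and by Bratten in general (\cite{Br}). Bratten and Corti showed that the conjecture holds for a globalization if and only if it holds for its dual (\cite{BC}). This gave the maximal globalization, and with Cor.~\ref{vogan} it gives the distribution globalization.

\m
For a minimal real parabolic subalgebra, Cor.~\ref{vogan} is Casselman's comparison theorem; proofs are in \cite{HT3}, \cite{BO} and \cite{LLY}. Wu and Zhang obtained the CW-property for real parabolic subalgebras of general linear groups (\cite{WZ}). We know of no earlier proof of Cor.~\ref{vogan} in general, and of no version of Thm.~\ref{main} for $\fm\ne\bar\fm$.

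\m
The difficulty is to prove that the differentials have closed range. Call a bounded complex of SF-representations \emph{good} if all of its homology groups are CW. For a complex $C$, let $H_*(\fn_x,C)$ denote the homology of the total complex $\Lambda\fn_x\otimes C$. The following is proved in \S\ref{crit}.

\begin{thm}\label{criterion}
A bounded complex $C$ of SF-representations of $G$ is good if and only if $H_*(\fn_x,C)$ is finite-dimensional for one point $x$ of each $G$-orbit in $X$.
\end{thm}

The proof embeds the homology of $C$ in that of a Dolbeault complex on $X$, which is then cut into pieces along the $G$-orbits. Duality of orbits is used to identify the pieces. A by-product is a closed range theorem for the orbits themselves.

\begin{thm}\label{closed}
Let $\gamma$ be a $G$-orbit in a flag manifold $Z$, and $\cE$ a homogeneous holomorphic vector bundle on $Z$. The tangential Cauchy--Riemann complex of $\cE$-valued Schwartz forms on $\gamma$ has closed range in every degree, and its cohomology groups are CW.
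\end{thm}

For the closed orbit this concerns all smooth forms, and for an open orbit the operator is $\db$.

\m
The strategy of localizing on $X$ and cutting along orbits comes from the analytic localization of Hecht and Taylor (\cite{HT1}). The counterparts of Thm.~\ref{closed} for the minimal and maximal globalizations go back to \cite{HT1} and to Kashiwara and Schmid (\cite{KS}). A smooth version for $Z=X$ is, as we understand it, announced in \cite{KS}; we do not use it. The double complex of \S\ref{crit} is of the type used by Carrell and Lieberman (\cite{CL}) and in the localization theory of Beilinson and Bernstein (\cite{BB}).

\section{Basic comparison}\label{basic}

We begin with a closure property, valid for any real reductive group. Note first that a morphism from an SF-representation to a CW-representation has closed range, because its source modulo its kernel is again CW.

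\begin{lem}\label{serre}
Let $H'\to H\to H''$ be three consecutive terms of the long homology sequence of a short exact sequence of complexes of SF-representations. If $H'$ and $H''$ are CW, then so is $H$.
\end{lem}

\begin{proof}
Write $H=\mathcal Z/\mathcal B$ as cycles modulo boundaries. The kernel $\mathcal Z_0$ of $\mathcal Z\to H''$ is closed and contains $\mathcal B$. There are a Fr\'echet space $F$, a continuous surjection $s:F\to\mathcal Z_0$ and a continuous map $f:F\to H'$ such that the class of $s(\phi)$ is the image of $f(\phi)$. Indeed, if $H'\to H$ comes from a chain map, let $F$ be the sum of the cycles of the source and the chains of the next degree of the target. If it is a connecting map, let $F$ consist of the chains of the middle complex whose boundary lies in the subcomplex.

The kernel of $H'\to H$ is the image of an SF-representation, namely the cycles of the preceding term, and so it is closed. Its preimage under $f$ is $s^{-1}(\mathcal B)$. Since $s$ is open, $\mathcal B$ is closed. Thus $H$ is an SF-representation, and its $K$-finite vectors lie in an exact sequence between two Harish-Chandra modules.
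\end{proof}

Applied to mapping cones, the lemma shows that a continuous equivariant quasi-isomorphism preserves the CW-property, in each degree and in both directions. It also shows that a complex with a finite filtration by closed subcomplexes is good if the successive quotients are good.

\m
We now prove Thm.~\ref{main} for $Z=X$, using two known results.
\begin{enumerate}
\item[(a)] If $x\in X$ is special, then $H_*(\fn_x,V)$ is finite-dimensional and maps isomorphically to $H_*(\fn_x,V^\omega)$ (\cite{HT2}, see also \cite{Br}). Here $V^\omega$ is the minimal globalization. For a principal series it is the space of real-analytic sections (\cite{S}).
\item[(b)] Let $Y$ be a real-analytic manifold, and $\mathcal M$ a bounded complex of right $\cD$-modules on a complexification, with regular holonomic homology. Then $\mathcal M\otimes^L_\cD\mathcal C^\omega_Y\to\mathcal M\otimes^L_\cD\mathcal C^\infty_Y$ is a quasi-isomorphism (Kashiwara \cite{K1}, \S8, see also \cite{KSa}, \S6).
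\end{enumerate}

\begin{prop}\label{borel}
If $x\in X$ is special, then $H_*(\fn_x,V)\to H_*(\fn_x,V^\infty)$ is an isomorphism for every Harish-Chandra module $V$.
\end{prop}

\begin{proof}
Put $\fn=\fn_x$. First let $I$ be induced from an irreducible finite-dimensional representation of a minimal parabolic subgroup $P$ of $G$. Then $I^\omega$ and $I^\infty$ are the analytic and the smooth sections of a bundle on $Y=G/P$, which has the complexification $Y^\C=G^\C/P^\C$. Locally, as a bundle with $\fg$-action, it is a sum of algebraic homogeneous bundles $\mathcal F$ on $Y^\C$, each twisted by a character $\nu$ of the Lie algebra of $P^\C$.

The sheaf versions of $\Lambda\fn\otimes I^\omega$ and $\Lambda\fn\otimes I^\infty$ therefore arise locally by tensoring $\mathcal C_Y^\omega$ and $\mathcal C_Y^\infty$ with the complexes $\Lambda\fn\otimes\mathcal F\otimes_{\mathcal O}\cD_\nu$. These consist of locally free modules over a ring $\cD_\nu$ of twisted differential operators. Their homology sheaves are coherent and equivariant under $\exp\fn$, which has finitely many orbits in $Y^\C$. Hence they are regular holonomic (\cite{K2}, \S9). By (b) the two complexes of sheaves on $Y$ are quasi-isomorphic. Their terms have no higher cohomology, so $H_*(\fn,I^\omega)\cong H_*(\fn,I^\infty)$. By (a) we conclude that $H_*(\fn,I^\infty/I)=0$.

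The functor $R(V)=V^\infty/V$ is exact. Suppose that $H_{p+1}(\fn,R(V'))=0$ for all $V'$, as is the case for large $p$. An irreducible $V$ embeds in some $I$ as above, by Casselman's subrepresentation theorem, and
\[
H_{p+1}(\fn,R(I/V))\to H_p(\fn,R(V))\to H_p(\fn,R(I))
\]
is exact. So $H_p(\fn,R(V))=0$ for irreducible $V$, and then for all $V$. Descending induction on $p$ finishes the proof.
\end{proof}

\section{Cohomology of orbits}\label{orbits}

Let $\gamma=G/G_z$ be an orbit in $Z$. Its antiholomorphic tangent space at $z$ is $\fq_z/(\fq_z\cap\bar\fq_z)$. A \emph{$(\fq_z,G_z)$-module} is an SF-representation $W$ of $G_z$ with a compatible continuous action of $\fq_z$. We write $\cS(\gamma,W)$ for the complex of Schwartz sections of the homogeneous bundles with fibers
\[
\Lambda^j\big(\fq_z/(\fq_z\cap\bar\fq_z)\big)^*\otimes W,
\]
with the tangential Cauchy--Riemann operator as differential. Forms of degree $j$ are placed in homological degree $-j$. If $W$ is a bounded complex, we take the total complex.

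\m
We use the following standard properties of Schwartz sections (\cite{dC}; \cite{CS}, \S\S6--8). The terms of $\cS(\gamma,W)$ are SF-representations of $G$, and they depend exactly on $W$. If $E$ is finite-dimensional and $C$ is an SF-representation of $G$, then
\begin{equation}\label{tensor}
\cS(\gamma,E\otimes C)=\cS(\gamma,E)\hot C.
\end{equation}
Finally, Borel's lemma holds: along a closed Nash submanifold of a Nash manifold, every formal power series in the normal directions with Schwartz coefficients is the Taylor series of a Schwartz section, and the sections with zero Taylor series are the Schwartz sections on the complement.

\m
For a homogeneous holomorphic bundle $\cE$ on $Z$ and a $G$-invariant open set $U$, let $\cA_U(\cE)$ be the Dolbeault complex of smooth $\cE$-valued forms on $Z$ which vanish to infinite order on $Z\setminus U$. The next lemma is the formal Cauchy--Kowalevski theorem, in the form which we need.

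\begin{lem}\label{formal}
Let $U'\subset U$ be invariant open sets with $U\setminus U'=\gamma$, let $E$ be the fiber of $\cE$ at $z\in\gamma$, and let $C$ be an SF-representation of $G$. Then restriction is a quasi-isomorphism
\[
\big(\cA_U(\cE)/\cA_{U'}(\cE)\big)\hot C\longrightarrow\cS(\gamma,E\otimes C).
\]
\end{lem}

\begin{proof}
Completed tensor product with $C$ preserves exact sequences of nuclear Fr\'echet spaces. By (\ref{tensor}) we may therefore take $C=\C$.

Since $G$ is a real form, $T\gamma+iT\gamma=TZ$ along $\gamma$. Hence $d\rho\mapsto\db\rho$ embeds the complexified conormal bundle $N^*$ of $\gamma$ in the bundle of $(0,1)$-covectors, with quotient the dual of $T^{0,1}\gamma$. Let $\cJ$ be the differential ideal generated by $\rho$ and $\db\rho$, where $\rho$ runs through the functions vanishing on $\gamma$. Its powers define a filtration $\cJ^k$ of $\cA_U/\cA_{U'}$. By Borel's lemma this filtration is complete and separated, and its first quotient is $\cS(\gamma,E)$.

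Filter $\cJ^k/\cJ^{k+1}$ by the tangential degree. The graded pieces are the Schwartz sections of
\[
\Lambda^j(T^{0,1}\gamma)^*\otimes\cE\otimes\bigoplus_{r+s=k}S^rN^*\otimes\Lambda^sN^*,
\]
with the Koszul differential induced by $\rho\mapsto\db\rho$. For $k>0$ this is an exact complex of vector bundles. So $\cJ^k/\cJ^{k+1}$ is acyclic for $k>0$, and by completeness $\cJ^1$ is acyclic.
\end{proof}

Now let $\fn$ and $\fb$ denote the homogeneous bundles on $X$ with fibers $\fn_x$ and $\fb_x$. The quotients $\fb_x/\fn_x$ are canonically identified, so a linear form $\lambda$ on one of them is a character of every $\fb_x$. For a bounded complex $C$ of SF-representations we consider two families of complexes:
\begin{equation}\label{families}
W_x=\Lambda\fn_x\otimes C\qquad\text{and}\qquad W_x=\Lambda\fb_x\otimes C.
\end{equation}
The first computes $H_*(\fn_x,C)$. The second is given the differential which computes $H_*(\fb_x,C\otimes\C_{-\lambda})$. In both cases $W_x$ is a complex of $(\fb_x,G_x)$-modules for the tensor product action, without any twist by $\lambda$.

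\m
The differentials depend holomorphically and equivariantly on $x$. We can therefore form the total Dolbeault complex $\cA(W)$, whose underlying space is $\cA_X(\Lambda\fn)\hot C$, respectively $\cA_X(\Lambda\fb)\hot C$. Exhaust $X$ by invariant open sets, adding one orbit at a time. Lemma~\ref{formal} then gives:
\begin{equation}\label{cut}
\parbox{0.86\textwidth}{\it $\cA(W)$ has a finite filtration by closed subcomplexes, with one quotient for each orbit $\gamma=G.x$, and this quotient maps quasi-isomorphically to $\cS(\gamma,W_x)$.}
\end{equation}

\begin{prop}\label{standard}
Let $\gamma=G.x$ be an orbit in $X$, and $W$ a bounded complex of $(\fb_x,G_x)$-modules with finite-dimensional homology. Then $\cS(\gamma,W)$ is good.
\end{prop}

\begin{proof}
We may take $x\in\gamma\cap\kappa$, where $\kappa$ is dual to $\gamma$. The boundaries of $W$ have finite codimension in the cycles, so they are closed. The canonical truncations $\tau_{\ge k}W$ filter $W$, with quotients mapping quasi-isomorphically to the $H_k(W)$. By Lemma~\ref{serre} and exactness of $\cS(\gamma,\cdot)$, it suffices to treat an irreducible finite-dimensional module $E$. Such a module is trivial on $\fn_x$ and is a character of the $\theta$-stable Cartan subgroup $T\subset G_x$. It is determined by its differential $\lambda$ and its restriction to $T\cap K$.

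\smallskip\noindent
\emph{Step 1: $\operatorname{Re}\lambda$ is sufficiently negative on the coroots of the roots of $\fn_x$.}
The character $E|_{T\cap K}$ defines a $K^\C$-homogeneous $\lambda$-twisted connection on $\kappa$. Let $V$ be the Harish-Chandra module of global sections of its $\cD$-module direct image in $X$. For $\lambda$ as above, this direct image is the localization of $V$, and its derived fiber at $y$ is the generalized $\lambda$-eigenspace $H_*(\fn_y,V)_\lambda$ (\cite{BB}, \cite{HMSW}). By base change this eigenspace is zero for $y\notin\kappa$. For $y=x$ it is $E$, in the single degree $c=\operatorname{codim}\kappa$.

By duality, each orbit $\gamma'\neq\gamma$ contains a special point $y\notin\kappa$. So Prop.~\ref{borel} gives $H_*(\fn_y,V^\infty)_\lambda=0$ on $\gamma'$. It also gives $H_*(\fn_x,V^\infty)_\lambda=E$, in degree $c$.

Take the second family in (\ref{families}) with $C=V^\infty$, and call it $W'$. By the Hochschild--Serre spectral sequence, $W'_y$ is acyclic for $y\notin\gamma$, and
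\[
H_{c+k}(W'_x)=E\otimes\Lambda^k\ft,
\]
with trivial action on $\Lambda^k\ft$. On the other hand, $\cA(W')$ is good: filtering by the exterior degree, one obtains quotients with homology $H^q(X,\Lambda^p\fb)\otimes V^\infty$, and the first factor is finite-dimensional. By (\ref{cut}) and Lemma~\ref{serre}, $\cS(\gamma,W'_x)$ is good.

Shift degrees so that $c=0$, and put $S_k=\cS(\gamma,\tau_{\geq k}W'_x)$ and $R=\cS(\gamma,E)$. Then $S_0$ is good, $S_k$ is acyclic for large $k$, and
\[
H_i(S_k/S_{k+1})=H_{i-k}(R)\otimes\Lambda^k\ft .
\]
Suppose that $H_i(R)$ is CW for $i<p$, which is true for very negative $p$. By Lemma~\ref{serre} and descending induction on $k$, $H_i(S_k)$ is CW for $i<p+k$. The exact sequence
\[
H_p(S_0)\to H_p(S_0/S_1)\to H_{p-1}(S_1)
\]
then shows that $H_p(R)$ is CW. By induction on $p$, the complex $R$ is good.

\smallskip\noindent
\emph{Step 2: $\lambda$ is arbitrary.}
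Let $F$ be an irreducible representation of $G^\C$ whose lowest weight $\nu$ is very negative on all positive coroots. The quotient map $F\to F/\fn_xF=\C_\nu$ is a non-zero vector of $F^*\otimes\C_\nu$ which is invariant under the Borel subgroup. Exterior multiplication by it gives a finite exact sequence
\[
0\to E\to F^*\otimes E\otimes\C_\nu\to\Lambda^2F^*\otimes E\otimes\C_{2\nu}\to\cdots\to0 .
\]
Step 1 applies to $E\otimes\C_{k\nu}$ for all $k\geq1$. By (\ref{tensor}), $\cS(\gamma,\cdot)$ takes every term after $E$ to a good complex. Lemma~\ref{serre} now shows that $\cS(\gamma,E)$ is good.
\end{proof}

\noindent{\it Proof of Theorem \ref{closed}.}
Let $\pi:X\to Z$ be the projection and $U\subset Z$ an invariant open set. We claim that the pull-back $\cA_U(\cE)\to\cA_{\pi^{-1}U}(\pi^*\cE)$ is a quasi-isomorphism. Filtering by the degree along the base reduces this to the Dolbeault complex along the fibers. The fibers are flag manifolds, so their structure sheaves have no higher cohomology. The fiberwise Hodge homotopy proves the claim, since it preserves vanishing to infinite order along unions of fibers.

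The complex $\cA_{\pi^{-1}U}(\pi^*\cE)$ is good by Lemma~\ref{formal} and Prop.~\ref{standard}. Hence so is $\cA_U(\cE)$. Now choose $U'\subset U$ with $U\setminus U'=\gamma$, and apply Lemmas \ref{serre} and \ref{formal}. \hfill$\square$

\section{Description of the homology}

\subsection{The closed range criterion}\label{crit}

{\it Proof of Theorem \ref{criterion}.}
If $C$ is good, then $H_i(\fn_x,H_j(C))$ is finite-dimensional at special points, by Prop.~\ref{borel}. Hence so is $H_*(\fn_x,C)$, and by homogeneity this holds at all points.

\m
Conversely, assume the finiteness condition and let $W$ be the first family in (\ref{families}). By (\ref{cut}) and Prop.~\ref{standard}, $\cA(W)$ is good. The constant functions give an equivariant chain map $\iota:C\to\cA(W)$. It suffices to show that $\iota$ is injective on homology. For then $H_p(C)$ injects continuously into a CW-representation, so it is Hausdorff and is itself CW.

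\m
The Killing form identifies $\fn$ with the holomorphic cotangent bundle of $X$. Thus $\cA(W)$ is the space of $C$-valued forms of all types $(p,q)$. Its differential is $\db+\delta+d_C$, where the Lie algebra differential $\delta$ lowers $p$ by one, and the three summands anticommute.

Fix a Hermitian metric on $X$. Let $\mathcal H$ be the space of $\db$-harmonic forms, $\Pi$ the projection onto it, and $h$ the Hodge homotopy, so that $1-\Pi=\db h+h\db$. These operators act on the form factor only. The operator $\delta h$ is nilpotent. By the homological perturbation lemma,
\[
\Pi':=\Pi(1+\delta h)^{-1}:\cA(W)\to\mathcal H\otimes C
\]
intertwines $\db+\delta$ with the restriction $\delta'$ of $\Pi'\delta$ to $\mathcal H\otimes C$. The operator $\delta'$ raises $q-p$ by one. But $H^q(X,\Omega^p)=0$ for $p\ne q$, so $\delta'=0$.

Since $\Pi'$ also commutes with $d_C$, it is a chain map to $(\mathcal H\otimes C,d_C)$. The homotopy $h$ annihilates functions, so $\Pi'\iota$ is the inclusion of the direct summand $1\otimes C$. Therefore $\iota$ is injective on homology. \hfill$\square$

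\subsection{Stable Levi factors}

{\it Proof of Corollary \ref{vogan}.}
Let $L_1\subset L$ be the connected subgroup with complexified Lie algebra $[\fl,\fl]$, and put $K_1=K\cap L_1$. Consider the complex $C=\Lambda\fu\otimes V^\infty$ of SF-representations of $L$.

Let $\fb'$ be a Borel subalgebra of $\fl$ which is special for $L_1$, with nilradical $\fn'$. Then $\fb'+\fu$ is special for $G$. So
\[
H_*(\fn',C)=H_*(\fn'+\fu,V^\infty)
\]
is finite-dimensional by Prop.~\ref{borel}. By Thm.~\ref{criterion}, $H_p(C)$ is a CW-representation of $L_1$, and hence of $L$. Its $K_1$-finite and $(K\cap L)$-finite vectors coincide, because the $K_1$-isotypic components are finite-dimensional and have finite orbits under $K\cap L$.

\m
Let $C_{\rm f}\subset C$ be the subcomplex of $K_1$-finite vectors. Its homology consists of the $K_1$-finite vectors of $H_*(C)$. Consider
\[
\Lambda\fu\otimes V\overset{\phi}{\longrightarrow}C_{\rm f}\longrightarrow C .
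\]
The second map is an isomorphism on $\fn'$-homology, by Prop.~\ref{borel} applied to $L_1$ and the representations $H_j(C)$. So is the composition, by Prop.~\ref{borel} applied to $G$. Hence the mapping cone of $\phi$ has no $\fn'$-homology, for any special $\fb'$.

The groups $H_p(\fu,V)$ are Harish-Chandra modules (\cite{Br}), and thus so are the homology groups of this cone. Suppose that they do not all vanish, and let $M$ be the lowest non-zero one. Then $M/\fn'M=0$ for every special $\fb'$. Choose $\fb'$ inside the complexification of a minimal real parabolic subalgebra, with nilradical $\fn_0$. By Casselman's theorem $M/\fn_0M$ is non-zero and finite-dimensional, so $M/\fn'M\neq0$. This contradiction shows that $\phi$ is a quasi-isomorphism. \hfill$\square$

\subsection{Proof of the main theorem}

Let $z$ be an arbitrary special point, and write $\fq=\fq_z$ and $\fu=\fu_z$. We have
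\[
\fm=\fv^-+\fl+\fv,\qquad \fv=\fm\cap\bar\fu,\qquad \fv^-=\fm\cap\theta\fu ,
\]
and $a$ has positive eigenvalues on $\fv$ and negative ones on $\fv^-$. Put $\fu'=\fv+\fu$. Then $\fl+\fu'$ is a parabolic subalgebra to which Cor.~\ref{vogan} applies.

\m
Call a module over $\fv$ or $\fv^-$ \emph{locally nilpotent} if it is a union of finite-dimensional nilpotent submodules. By the Poincar\'e--Birkhoff--Witt theorem, it suffices that each root vector act locally nilpotently.

\begin{lem}\label{alg}
The element $a$ acts locally finitely on $H_p(\fu,V)$, and the real parts of its eigenvalues are bounded below.
\end{lem}

\begin{proof}
Let $Y\in\fv^-$ be a root vector. Then $Y+\theta Y$ lies in $\mathfrak k\cap\fq$, where $\mathfrak k$ is the Lie algebra of $K^\C$. It is an eigenvector of $\xi-\bar\xi\in\mathfrak k$ with positive eigenvalue, so it acts locally nilpotently on $\Lambda\fu\otimes V$. On $M=H_p(\fu,V)$ it acts as $Y$, because $\theta Y\in\fu$. So $M$ is locally nilpotent over $\fv^-$.

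By the Casselman--Osborne theorem, applied first to $\fg$ and then to $\fm$, the element $a$ satisfies a polynomial equation on the space $M_0$ of $\fv^-$-invariants. Let $M_k$ be the annihilator of $(\fv^-)^{k+1}$ in $M$. Then $M=\bigcup M_k$, and $M_k/M_{k-1}$ embeds in $\operatorname{Hom}((\fv^-)^{\otimes k},M_0)$. The assertion follows.
\end{proof}

On the analytic side the roles of $\fv$ and $\fv^-$ are exchanged, and Liouville's theorem takes the place of $K$-finiteness. Let $C=\Lambda\fu\otimes V^\infty$, and let $C^*$ be its continuous dual. This is the cochain complex of $\fu$ with coefficients in $(V^\infty)^*$.

\begin{lem}\label{liouville}
The cohomology of $C^*$ is locally nilpotent over $\fv$.
\end{lem}

\begin{proof}
Let $Y\in\fv$ be a root vector, so that $\bar Y\in\fu$. For $t\in\C$ put $g(t)=\exp(tY+\bar t\bar Y)$. This is a unipotent element of $G_z$, depending polynomially on $t$ and $\bar t$. Modulo $\fu$ its logarithmic derivative is $Y\,dt$. Thus
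\[
g^{-1}\partial_{\bar t}g=A(t),\qquad g^{-1}\partial_tg=Y+B(t),
\]
where $A$ and $B$ are polynomials with values in $\fu$.

Let $c\in C^*$ be a cocycle and put $f(t)=g(t)c$. By Cartan's homotopy formula,
\[
\partial_{\bar t}f=de,\qquad\text{where } e(t)=g(t)\,i_{A(t)}c .
\]
For the same reason, $\partial_t^Nf(0)$ is cohomologous to $Y^Nc$ for every $N$.

By moderate growth, there are an exponent $m$ and a continuous seminorm on $C$ such that
\[
|\langle f(t),v\rangle|+|\langle e(t),v\rangle|\le(1+|t|)^m\|v\|\qquad(v\in C).
\]
Each derivative satisfies a bound of the same kind. Define
\[
u(t)=\frac1\pi\int_\C e(s)\Big(\frac1{t-s}+\mathbf 1_{\{|s|>1\}}\sum_{j=0}^{m+2}\frac{t^j}{s^{j+1}}\Big)\,d\operatorname{area}(s),
\]
the integral being taken after pairing with $v\in C$. Then $u$ is smooth, $u$ and its derivatives take values in $C^*$, and $\partial_{\bar t}u=e$. Moreover $\langle u(t),v\rangle$ has polynomial growth, with an exponent independent of $v$.

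Consequently $\langle f-du,v\rangle$ is an entire function of polynomial growth. It is therefore a polynomial, of degree less than some $N$ which does not depend on $v$. So $\partial_t^Nf(0)=d\,\partial_t^Nu(0)$, and $Y^Nc$ is a coboundary.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Let $I_k\subset U(\fv)$ be the sum of the eigenspaces of $a$ with eigenvalue greater than $k$. The quotient $U_k=U(\fv)/I_k$ is a finite-dimensional module for $L$ and for $\fv=\fu'/\fu$. For $M=V$ or $M=V^\infty$, let
\[
C_k(M)=\Lambda\fu'\otimes M\otimes U_k
\]
be the standard complex of $\fu'$ with coefficients in $M\otimes U_k$. The map $c\mapsto c\otimes1$ is an $L$-equivariant chain map $\Lambda\fu\otimes M\to C_k(M)$.

The module $U_k$ has an $L$-stable filtration with trivial action of $\fu'$ on the quotients. By Cor.~\ref{vogan}, Lemma~\ref{serre} and the five lemma, $H_p(C_k(V))$ is a Harish-Chandra module for $L$, and
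\begin{equation}\label{level}
H_p(C_k(V^\infty))=H_p(C_k(V))^\infty .
\end{equation}

By Shapiro's lemma, $H_*(\fu,V)=H_*(\fu',V\otimes U(\fv))$. By Lemma~\ref{alg} and the Hochschild--Serre spectral sequence, $a$ acts locally finitely on $H_*(\fu',V\otimes I_k)$, with eigenvalues of real part at least $k-\text{const}$. Hence, for each $\mu$ and all sufficiently large $k$,
\[
W_\mu=H_p(\fu,V)_\mu\;\cong\;H_p(C_k(V))_\mu .
\]
In particular, $W_\mu$ is a Harish-Chandra module.

\m
Let $\widehat C=\varprojlim C_k(V^\infty)$. This is a complex of Fr\'echet spaces, and the transition maps are surjective. Each group in (\ref{level}) is a finite sum of generalized eigenspaces of $a$, and each eigenspace is eventually equal to $W_\mu^\infty$. So the Mittag-Leffler condition holds, and we obtain a continuous bijection
\[
H_p(\widehat C)\longrightarrow\prod_\mu W_\mu^\infty .
\]

It remains to show that $C\to\widehat C$ is a quasi-isomorphism. The dual $\widehat C^{\,*}$ is the cochain complex of $\fu'$ with coefficients in $(V^\infty)^*\otimes\mathcal P$, where $\mathcal P=\varinjlim U_k^*$ is the space of polynomials on the unipotent group $\exp\fv$. The Hochschild--Serre spectral sequence for $\widehat C^{\,*}$ begins with
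\[
H^i\big(\fv,H^j(C^*)\otimes\mathcal P\big).
\]
If $M$ is a locally nilpotent $\fv$-module, then $H^i(\fv,M\otimes\mathcal P)$ vanishes for $i>0$, and for $i=0$ evaluation at the identity maps it isomorphically to $M$. For $M=\C$ this is the polynomial Poincar\'e lemma, and the general case follows by extensions and direct limits. By Lemma~\ref{liouville}, $\widehat C^{\,*}\to C^*$ is therefore a quasi-isomorphism.

The mapping cone of $C\to\widehat C$ is thus a complex of Fr\'echet spaces whose dual is exact. By the closed range theorem and the Hahn--Banach theorem, it is exact itself. So $H_p(C)\to\prod_\mu W_\mu^\infty$ is a continuous bijection. It follows that $H_p(C)$ is Hausdorff, and by the open mapping theorem this map is a topological isomorphism. By construction it is the identity on each $W_\mu$. \hfill$\square$

\subsection{Moving the cycle}

We conclude by noting that, for $Z=X$, the comparison persists on the deformed cycles. Let $G$ be simple and non-compact, and let $\widetilde\Omega\subset G^\C$ be the preimage of $\Omega_{AG}\subset G^\C/K^\C$.

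By \cite{HN}, Prop.~1 and \S3.2, for $g\in\widetilde\Omega$ the intersection $M_g=g(\kappa)\cap\gamma$ is transversal and equals the intersection of the closures. The cycles $M_g$ therefore form a locally trivial family over $\widetilde\Omega$. By \cite{KrS}, the orbit map of each $v\in V$ extends holomorphically to a map $\widetilde\Omega\to V^\infty$. Each $g\in\widetilde\Omega$ thus defines a map $V\to V^\infty$ which is compatible with $\operatorname{Ad}(g)$.

\begin{prop}
For $g\in\widetilde\Omega$ and $x\in M_g$, the induced map $H_p(\fn_{g^{-1}x},V)\to H_p(\fn_x,V^\infty)$ is an isomorphism.
\end{prop}

\begin{proof}
Join $(g,x)$ to a point $(e,x_0)$ by a smooth path $(g_t,x_t)$ with $x_t\in M_{g_t}$. Choose smooth paths $h_t\in G$ and $k_t\in K^\C$, starting at $e$, with $x_t=h_tx_0$ and $g_t^{-1}x_t=k_tx_0$. Then $b_t=h_t^{-1}g_tk_t$ lies in $\widetilde\Omega$ and fixes $x_0$. It induces a map
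\[
\Phi_t:H_p(\fn_{x_0},V)\to H_p(\fn_{x_0},V^\infty)
\]
of finite-dimensional spaces, which satisfies the linear equation $\dot\Phi_t=(\dot b_tb_t^{-1})\Phi_t$. By Prop.~\ref{borel}, $\Phi_0$ is invertible. Hence so is $\Phi_1$, which differs from the map in question only by the actions of $h_1$ and $k_1$.
\end{proof}

\end{document}
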